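\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main-thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title[Arithmetic Ranks of Locally Complete Intersections]{Arithmetic Ranks of Locally Complete Intersection Ideals}
\author{Claude}
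\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal in a Noetherian ring that is locally generated by $c$ elements. A classical problem asks how many elements are needed to generate $I$ up to radical. The known general bounds grow with the dimension of the ring, even for ideals of smooth subvarieties of affine space. We show that $c+1$ elements always suffice, which is best possible for every $c \geq 1$. In particular, every smooth affine variety of codimension $c$ is an intersection of $c+1$ hypersurfaces. The proof rests on showing that every affine open subset of an affine scheme is a union of two principal open sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative Noetherian ring and $I \subseteq R$ be an ideal. The \emph{arithmetic rank} of $I$, written $\ara I$, is the least number of elements generating an ideal with the same radical as $I$, or equivalently, the least number of equations defining the closed set $V(I)$. The study of this number goes back to Kronecker; see the survey \cite{Lyubeznik:survey}. In its modern form, Kronecker's theorem says that $\ara I \leq \dim R + 1$, and Storch \cite{Storch} and Eisenbud and Evans \cite{Eisenbud:Evans} improved the bound to $n$ for a polynomial ring in $n$ variables over a field. One expects to do better when $I$ needs few generators locally. However, Forster's local-global bound \cite{Forster} on the number of generators is the maximum of $\mu(I_\p) + \dim R/\p$ over all primes $\p$, and characteristic classes show that a term depending on the dimension is unavoidable there. This leaves the following problem.

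\begin{question} \label{main:question}
If $I$ is locally generated by $c$ elements, how large can $\ara I$ be? In particular, is the number of equations needed to define a smooth affine variety bounded in terms of its codimension alone?
\end{question}

Most work on this problem concerns a locally complete intersection $X \subseteq \Aff^n$ of codimension $c$, where a question of Murthy \cite{Murthy} asks whether $c$ equations suffice. This was proved for curves in $\Aff^3$ by Ferrand \cite{Ferrand} and Szpiro \cite{Szpiro}, for curves in $\Aff^n$ by Mohan Kumar \cite{Mohan:Kumar}, and for $X$ with trivial conormal bundle by Boraty\'nski \cite{Boratynski}. For arbitrary $X$ without isolated points, Lyubeznik \cite{Lyubeznik:affine} showed that $n-1$ equations are enough, with further improvements in special cases. To our knowledge, no bound independent of $n$ has appeared, even for smooth varieties of codimension two. We answer Question \ref{main:question} by finding the optimal bound over all Noetherian rings.

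\begin{main-thm}
Let $I$ be a proper ideal in a Noetherian ring $R$, and let $c \geq 1$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\Spec R \setminus V(I)$ is affine, then $\ara I \leq 2$.
\item If $I_\p$ has analytic spread at most $c$ for all $\p \in V(I)$, for example if $I$ is locally generated by $c$ elements, then $\ara I \leq c+1$.
\item If $\ara I_\p \leq c$ for all $\p \in V(I)$, then $\ara I \leq c+2$.
\end{enumerate}
The bounds in \textnormal{(a)} and \textnormal{(b)} are sharp. In particular, a locally complete intersection ideal of pure height $c$ has arithmetic rank $c$ or $c+1$.
\end{main-thm}

For a locally complete intersection $X \subseteq \Aff^n$, part (b) replaces $n-1$ with $n - \dim X + 1$. This is one equation more than Murthy's question asks for, and we do not settle that question. Our examples of sharpness lie in other smooth affine varieties, so the last equation cannot be removed by any argument valid for all regular rings.

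The heart of the matter is part (a), which holds over every commutative ring. Its proof is an explicit procedure that turns three equations into two, using regular functions on the complement of $V(I)$ that may have poles along $V(I)$. For the other two parts, we find $c-1$ or $c$ elements of $I$, respectively, whose common zeros outside $V(I)$ form an affine scheme. The same method applies to singular varieties of codimension two. For instance, four polynomials define the cone over any smooth projective variety of codimension two.

\begin{notation}
All rings are commutative with identity. Except in \S\ref{affine:section}, the ring $R$ is Noetherian, and $I$ always denotes an ideal of $R$. We write $D(f) = \Spec R \setminus V(f)$ for $f \in R$. Given a sequence $\mathbf{h} = h_1, \dots, h_m$ of elements of $I$, we set
\[ U(\mathbf{h}) = \Spec R/(\mathbf{h}) \setminus V(I), \]
viewed as an open subscheme of $\Spec R/(\mathbf{h})$. The empty scheme counts as affine.
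\end{notation}

In \S\ref{background:section}, we collect the facts we need about blowups and affine schemes. Part (a) of the Main Theorem is proved in \S\ref{affine:section}. In \S\ref{spread:section}, we prove part (b) and the sharpness statements, and we treat varieties of codimension two. Part (c) is proved in \S\ref{local:global:section}.

\section{Background} \label{background:section}

\subsection{Blowups and Analytic Spread}

Suppose that $I = (a_0, \dots, a_N)$. These generators embed the blowup $P = \Proj \bigoplus_{j \geq 0} I^j$ as a closed subscheme of $\PP^N_R$. The projection $\pi : P \to \Spec R$ is an isomorphism away from $V(I)$, and $I\OO_P$ is locally principal. For $\p \in V(I)$ with residue field $\kappa(\p)$, the \emph{analytic spread} of $I_\p$ is
\[ \ell(I_\p) = \dim \Big( \bigoplus_{j \geq 0} I^j \otimes_R \kappa(\p) \Big) = \dim \pi^{-1}(\p) + 1. \]
It is at most the minimal number of generators $\mu(I_\p)$. The theory of reductions of Northcott and Rees \cite{Northcott:Rees} gives $\ara I_\p \leq \ell(I_\p)$, and part (b) of the Main Theorem can be read as a global form of this inequality.

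To lower the dimensions of all fibers of $\pi$ at once, we use the following special case of a theorem of Gabber, Liu, and Lorenzini.

\begin{thm}[{\cite[5.1]{GLL}}] \label{GLL}
Let $Y \subseteq \PP^N_R$ be a closed subscheme. For all $d \gg 0$, there is a global section of $\OO_Y(d)$ whose zero locus contains no positive-dimensional irreducible component of any fiber of $Y \to \Spec R$.
\end{thm}

By Serre vanishing, for $d \gg 0$ such a section is the restriction of a form of degree $d$ with coefficients in $R$.

\subsection{Criteria for Affineness}

Recall that being an affine morphism is local on the target and is preserved by composition and base change. In particular, the inclusion of the complement of a locally principal closed subscheme is an affine morphism. We also need two standard criteria, the second of which is due to Chevalley.

\begin{prop}[{\cite[Exercises II.2.17 and III.4.2]{Hartshorne}}] \label{affine:criteria}
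Let $X$ be a scheme.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $f_1, \dots, f_r$ generate the unit ideal of $\Gamma(X, \OO_X)$ and the nonvanishing locus of each $f_i$ is affine, then $X$ is affine.
\item If $Y \to X$ is a finite surjective morphism of Noetherian separated schemes and $Y$ is affine, then $X$ is affine.
\end{enumerate}
\end{prop}

\section{The Affine Complement Case} \label{affine:section}

In this section, $R$ is an arbitrary commutative ring.

\begin{thm} \label{two:equations}
If $U = \Spec R \setminus V(I)$ is affine, then there are $f, g \in I$ such that $U = D(f) \cup D(g)$. In particular, $\ara I \leq 2$.
\end{thm}

We will work in the ring $\Gamma(U, \OO_U)$ and use only one property of the image of $I$ there. Call a subset $T$ of a ring $B$ \emph{absorbing} if $T$ is an additive subgroup closed under multiplication and if, for all $x \in T$ and $b \in B$, there is an $N \geq 1$ with $bx^N \in T$. The same then holds for all larger $N$. This condition is modeled on the behavior of topologically nilpotent elements in the rings studied by Huber \cite{Huber}. Adding equations together in order to reduce their number is a familiar device from \cite{Eisenbud:Evans} and \cite{Schmitt:Vogel}. In the first lemma, the sum is arranged so that a given element of $B$ satisfies a monic equation modulo it.

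\begin{lemma} \label{exchange}
Let $T \subseteq B$ be absorbing. Suppose that $w, x \in T$, that $b, y \in B$, and that $t = bx + y$ satisfies $(w, t) = B$. Then there are $w', z \in T$ and an integer $p \geq 1$ such that
\[ (w', t) = B \qquad \text{and} \qquad t(t-y)^p \equiv z \pmod{w'}. \]
\end{lemma}

\begin{proof}
First choose $p \geq 1$ with $tx^p \in T$, and then choose $q \geq 1$ with $b^pw^q \in T$. Set
\[ w' = tx^p - w^q \qquad \text{and} \qquad z = b^pw^q. \]
Both elements belong to $T$, and $(w', t) = (w^q, t) = B$. Since $bx = t - y$, we have $b^pw' = t(t-y)^p - z$.
\end{proof}

\begin{lemma} \label{one:coefficient}
In the setting of the preceding lemma, suppose in addition that $y \in T$. Then two elements of $T$ generate the unit ideal of $B$.
\end{lemma}

\begin{proof}
Let $w'$, $z$, and $p$ be as in Lemma \ref{exchange}. Since $y, z \in T$, we can choose $N \geq 1$ so that $t^jy^N$ and $t^jz^N$ lie in $T$ for all $0 \leq j \leq p$. Set $K = p + (p+2)N$.

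Grade the polynomial ring $\ZZ[\tau, Y, Z]$ by $\deg \tau = \deg Y = 1$ and $\deg Z = p+1$. The polynomial $F = \tau(\tau - Y)^p - Z$ is homogeneous, and it is monic of degree $p+1$ in $\tau$. Hence, the remainder $G$ of $\tau^K$ on division by $F$ is an integer combination of monomials $\tau^jY^aZ^e$ with
\[ j \leq p \qquad \text{and} \qquad j + a + (p+1)e = K. \]
By the choice of $K$, each of these monomials has $a \geq N$ or $e \geq N$, so that $t^jy^az^e \in T$. It follows that $g = G(t, y, z)$ belongs to $T$. On the other hand, $F(t, y, z) \in (w')$, and so $g \equiv t^K \pmod{w'}$. Therefore, $(w', g) = (w', t^K) = B$.
\end{proof}

\begin{lemma} \label{shortening}
If an absorbing subset $T \subseteq B$ generates the unit ideal, then so do two of its elements.
\end{lemma}

\begin{proof}
Suppose first that $b_1x_1 + b_2x_2 + b_3x_3 = 1$ with $x_i \in T$ and $b_i \in B$. Set $y = b_2x_2$ and $t = b_1x_1 + y$, so that $(x_3, t) = B$. Lemma \ref{exchange}, applied with $w = x_3$ and $x = x_1$, gives $w', z \in T$ and $p \geq 1$ such that $(w', t) = B$ and $t(t-y)^p \equiv z \pmod{w'}$. The difference $t^{p+1} - t(t-y)^p$ is a multiple of $y$, so it equals $b'x_2$ for some $b' \in B$. Thus,
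\[ t' = b'x_2 + z \equiv t^{p+1} \pmod{w'}, \]
and consequently $(w', t') = B$. As $w'$, $x_2$, and $z$ all lie in $T$, Lemma \ref{one:coefficient} applies to $w'$ and $t'$, and it produces the two required elements.

In general, suppose that $x_1, \dots, x_r \in T$ generate the unit ideal and $r \geq 3$. The image of $T$ in $B/(x_4, \dots, x_r)$ is absorbing, and the images of $x_1, x_2, x_3$ generate the unit ideal there. By the previous paragraph, there are $f, g \in T$ with $(f, g, x_4, \dots, x_r) = B$. The lemma follows by induction on $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two:equations}]
Let $B = \Gamma(U, \OO_U)$, so that $U = \Spec B$. Let $\rho : R \to B$ be the restriction map, and set $T = \rho(I)$. Clearly, $T$ is an additive subgroup closed under multiplication. For $x \in I$, the nonvanishing locus of $\rho(x)$ in $U$ is $D(x)$, so $\rho$ induces an isomorphism $R_x \cong B_{\rho(x)}$. Hence, for each $b \in B$, we have $b\rho(x)^N \in \rho(R)$ for some $N$, and then $b\rho(x)^{N+1} \in T$. This shows that $T$ is absorbing.

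The elements of $I$ have no common zero on $U = \Spec B$, so $T$ generates the unit ideal. By Lemma \ref{shortening}, there are $f, g \in I$ with no common zero on $U$. This says that $U \subseteq D(f) \cup D(g)$, and the reverse inclusion holds because $f, g \in I$.
\end{proof}

Applying the theorem to the image of $I$ in $R/(\mathbf{h})$ gives the form in which we will use it.

\begin{cor} \label{affine:residual}
If $\mathbf{h} = h_1, \dots, h_m$ are elements of $I$ such that $U(\mathbf{h})$ is affine, then $\ara I \leq m+2$.
\end{cor}

\begin{rmk}
The equations are short enough to write down when $I = (x_1, x_2, x_3)$ is an invertible ideal in a domain. Choose $y_i \in I^{-1}$ with $\sum x_iy_i = 1$, and set
\[ t = x_1y_1 + x_2y_2, \qquad w = tx_1 - x_3^2, \qquad z = y_1x_3^2, \qquad t' = tx_2y_2 + z. \]
Then $t, t' \in R$ and $w, z \in I$, so that
\[ f = t'x_2 - w^2 \qquad \text{and} \qquad g = zt' + ty_2w^2 \]
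belong to $I$. One checks that $t'^2 = g + ty_2f$ and $t^2 = t' + y_1w$. At a point outside $V(I)$, the $y_i$ are regular, so the vanishing of $f$ and $g$ would force that of $t'$, $w$, $t$, and $x_3$ in turn. This contradicts $t + x_3y_3 = 1$, and so $V(f, g) = V(I)$.
\end{rmk}

\begin{rmk}
For Noetherian $R$, the hypothesis of Theorem \ref{two:equations} says that $H^i_I(R) = 0$ for all $i > 1$. No bound on $\ara I$ follows from vanishing for all $i > 2$. Indeed, in positive characteristic, the ideal of maximal minors of a generic $m \times (m+1)$ matrix has this property by \cite[III.4.1]{Peskine:Szpiro}, while its arithmetic rank is $m+1$ by \cite{Bruns:Schwanzl}.
\end{rmk}

\section{The Analytic Spread Bound and Affine Varieties} \label{spread:section}

In this section, we answer Question \ref{main:question}. We first prove the upper bound, then show that it is attained, and finally adapt the argument to varieties of codimension two that are not locally complete intersections.

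\begin{thm} \label{spread:bound}
If $c \geq 1$ and $\ell(I_\p) \leq c$ for all $\p \in V(I)$, then $\ara I \leq c+1$.
\end{thm}

The theorem follows from the next lemma, which we state over an open subset for later use. For algebras of finite type over an algebraically closed field, its proof does not depend on Theorem \ref{GLL}.

\begin{lemma} \label{cutting}
Let $W \subseteq \Spec R$ be open, let $c \geq 1$, and suppose that $\ell(I_\p) \leq c$ for all $\p \in W \cap V(I)$. Assume either that $W = \Spec R$ or that $R$ is finitely generated over an algebraically closed field $k$. Then there are elements $\mathbf{h} = h_1, \dots, h_{c-1}$ of $I$ such that the inclusion $U(\mathbf{h}) \cap W \to W$ is an affine morphism.
\end{lemma}

\begin{proof}
Write $I = (a_0, \dots, a_N)$, and let $P \subseteq \PP^N_R$ be the blowup as in \S\ref{background:section}. Suppose that $Y \subseteq P$ is a closed subscheme whose fibers over $W$ have dimension at most $e$, where $e \geq 1$. We claim that there is a form $H$ of positive degree such that the fibers of $Y \cap V(H)$ over $W$ have dimension at most $e-1$.

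If $W = \Spec R$, this is a consequence of Theorem \ref{GLL}. Otherwise, fix $d > \dim R$, and let $E$ be the affine space of forms of degree $d$ in $N+1$ variables over $k$. By semicontinuity of fiber dimension for proper morphisms, the set
\[ \Gamma = \{(x, H) \in W \times E \mid \dim (Y_x \cap V(H)) \geq e\} \]
is closed. Its fiber over a closed point $x \in W$ consists of the forms vanishing on one of the finitely many $e$-dimensional components of $Y_x$. Each such component contains $d+1$ distinct points, and these impose independent conditions on forms of degree $d$. Hence,
\[ \dim \Gamma \leq \dim R + \dim E - (d+1) < \dim E. \]
Any form outside the image of $\Gamma$ in $E$ proves the claim.

The fibers of $P$ over $W$ have dimension at most $c-1$. Applying the claim $c-1$ times, we obtain forms $H_1, \dots, H_{c-1}$ of positive degree such that $Y = P \cap V(H_1, \dots, H_{c-1})$ has finite fibers over $W$. Let $Y_W$ be the preimage of $W$ in $Y$. The morphism $Y_W \to W$ is proper with finite fibers, so it is finite. Since $I\OO_Y$ is locally principal, the inclusion of $Y_W \setminus \pi^{-1}(V(I))$ into $Y_W$ is an affine morphism. Therefore, the composite
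\[ Y_W \setminus \pi^{-1}(V(I)) \longrightarrow W \]
is affine. Finally, set $h_i = H_i(a_0, \dots, a_N) \in I$. Away from $V(I)$, the inverse of $\pi$ is given by $[a_0 : \cdots : a_N]$, so $\pi$ identifies the source of this composite with $U(\mathbf{h}) \cap W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spread:bound}]
Taking $W = \Spec R$ in Lemma \ref{cutting}, we find $c-1$ elements $\mathbf{h}$ of $I$ for which $U(\mathbf{h})$ is affine. Corollary \ref{affine:residual} then gives $\ara I \leq (c-1) + 2$.
\end{proof}

\begin{cor}
Over any field, a smooth closed subvariety of codimension $c$ in a smooth affine variety is the common zero set of $c+1$ regular functions. The same holds for every locally complete intersection subscheme of pure codimension $c$.
\end{cor}

The standard obstruction coming from cycle classes shows that the bound cannot be lowered.

\begin{prop} \label{sharpness}
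For every $c \geq 1$, there is a smooth complex affine variety with a smooth closed subvariety of codimension $c$ whose ideal has arithmetic rank $c+1$.
\end{prop}

\begin{proof}
For $r \geq 1$, let $Y_r$ be the variety of idempotent $(r+1) \times (r+1)$ complex matrices of trace one. It is smooth and affine. Sending a matrix to its image makes $Y_r$ a locally trivial bundle over $\PP^r$ with fiber $\Aff^r$, so this map is a homotopy equivalence. Let $X$ be a fiber of $Y_c \to \PP^c$. Then $X$ is smooth and irreducible of codimension $c$, and its class generates $H^{2c}(Y_c, \ZZ) \cong \ZZ$.

If $X$ were the zero set of $c$ functions, the cycle of their zero scheme would be $m[X]$ for some $m > 0$. This cycle represents the top Chern class of the trivial bundle of rank $c$ \cite[14.1]{Fulton}, so its cohomology class vanishes, which is a contradiction. Thus, the arithmetic rank is at least $c+1$, and equality holds by Theorem \ref{spread:bound}.
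\end{proof}

When $c = 1$, the subvariety above is a Cartier divisor, so its complement is affine. Hence, Theorem \ref{two:equations} is sharp as well.

\begin{rmk}
Let $I$ be the ideal of the preimage in $Y_r$ of a hyperplane of $\PP^r$. The invertible ideals with radical $I$ are the powers $I^m$. None of them is generated by fewer than $r+1$ elements, since the $r$-th power of its first Chern class is nonzero. So when $r \geq 2$, the two equations given by Theorem \ref{two:equations} necessarily define a scheme with embedded components. In contrast, the approach of \cite{Ferrand} and \cite{Szpiro} is to look for a thickening that is again a locally complete intersection.
\end{rmk}

In codimension two, cylinders over a variety can be used to avoid the points at which its ideal has large analytic spread.

\begin{thm} \label{codimension:two}
Let $k$ be an algebraically closed field, and let $I \subseteq k[x_1, \dots, x_n]$ be the ideal of an algebraic set $X \subseteq \Aff^n$ of pure codimension two. Let $\Sigma \subseteq X$ be the closed set of points at which $I$ needs more than two generators. If $\dim \Sigma \leq d$, where $d \geq 0$, then $\ara I \leq d+4$.
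\end{thm}

\begin{proof}
The set of tuples $(x, v_0, \dots, v_d) \in \Sigma \times X^{d+1}$ with $v_i \neq x$ for all $i$ has dimension at most
\[ d + (d+1)(n-2) < (d+1)(n-1). \]
Hence, the map sending such a tuple to $([x - v_0], \dots, [x - v_d]) \in (\PP^{n-1})^{d+1}$ is not dominant. Choose nonzero vectors $e_0, \dots, e_d \in k^n$ such that $([e_0], \dots, [e_d])$ is outside its image and no $[e_i]$ is a point at infinity of $X$. Projection along $e_i$ is then finite on $X$, so the map $X \times \Aff^1 \to \Aff^n$ given by $(v, s) \mapsto v + se_i$ is finite. Its image is a hypersurface $V(g_i)$ containing $X$, and so $g_i \in I$.

Consider the reduced affine scheme
\[ Y = \{(x, s_0, \dots, s_d) \in \Aff^n \times \Aff^{d+1} \mid x - s_ie_i \in X \text{ for all } i\}. \]
The projection $\nu : Y \to \Aff^n$ is finite, since $Y$ is the reduced fiber product of the finite maps above, and its image is $V(g_0, \dots, g_d)$. Let $Y^\circ \subseteq Y$ be the affine open set where $s_0 \cdots s_d \neq 0$. Then $\nu^{-1}(\Aff^n \setminus X) \subseteq Y^\circ$, and by the choice of the $e_i$, the image $\nu(Y^\circ)$ lies in $W = \Aff^n \setminus \Sigma$.

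By Lemma \ref{cutting} with $c = 2$, there is an $h \in I$ such that $U(h) \to W$ is an affine morphism; note that $U(h) \subseteq W$ because $\Sigma \subseteq X$. Consequently,
\[ \nu^{-1}(U(h)) = Y^\circ \times_W U(h) \]
is affine. It maps finitely onto $U(g_0, \dots, g_d, h)$, which is therefore affine by Proposition \ref{affine:criteria}(b). Corollary \ref{affine:residual} now gives $\ara I \leq (d+2) + 2$.
\end{proof}

\begin{cor}
Over an algebraically closed field, the affine cone over a smooth projective variety of codimension two is the zero set of four polynomials, which need not be homogeneous.
\end{cor}

\begin{proof}
The cone is smooth away from its vertex, so Theorem \ref{codimension:two} applies with $d = 0$.
\end{proof}

\section{Local and Global Arithmetic Ranks} \label{local:global:section}

It remains to compare $\ara I$ with the arithmetic ranks of the localizations of $I$, each of which is a lower bound for it. Equations defining $V(I)$ near different points need not generate the same ideal where both apply, so there is no single blowup to work with.

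\begin{thm} \label{local:global}
If $c \geq 1$ and $\ara I_\p \leq c$ for all $\p \in V(I)$, then $\ara I \leq c+2$.
\end{thm}

We will patch the local equations one open set at a time. This is possible because the affineness of $U(\mathbf{f})$ is unaffected by perturbations of high order.

\begin{lemma} \label{perturbation}
Let $\mathbf{f} = f_1, \dots, f_c$ be elements of $I$ such that $U(\mathbf{f})$ is affine. Then there is a $q \geq 1$ such that $U(\mathbf{h})$ is affine whenever $h_j \equiv f_j \pmod{I^q}$ for all $j$.
\end{lemma}

\begin{proof}
Set $A = R/(\mathbf{f})$. By Theorem \ref{two:equations}, there are $u, v \in I$ with $\sqrt{(\mathbf{f}, u, v)} = \sqrt{I}$. Since $U(\mathbf{f})$ is affine, the \v{C}ech cohomology group $A_{uv}/(A_u + A_v)$ of its structure sheaf is zero. Writing $1/uv$ as an element of $A_u + A_v$ and clearing denominators, we find an $N \geq 0$ such that
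\[ (uv)^N \in J = (\mathbf{f}, u^{N+1}, v^{N+1}). \]
As $\sqrt{J} = \sqrt{I}$, we may choose $q \geq 1$ with $I^q \subseteq IJ$.

Suppose that $h_j \equiv f_j \pmod{I^q}$ for all $j$, and set $J' = (\mathbf{h}, u^{N+1}, v^{N+1})$. Then $J = J' + IJ$, so by Nakayama's lemma, there is an $s \in 1 + I$ with $JR_s = J'R_s$. In the ring $A' = R_s/(\mathbf{h})$, it follows that $(u, v)$ has the same radical as $IA'$ and that
\[ (uv)^N = \alpha u^{N+1} + \beta v^{N+1} \]
for some $\alpha, \beta \in A'$. Thus, $U(\mathbf{h}) \cap D(s)$ is the union of $\Spec A'_u$ and $\Spec A'_v$, and the formulas
\[ \varphi = \frac{u^N - \beta v}{u^{N+1}} = \frac{\alpha}{v^N} \qquad \text{and} \qquad \psi = \frac{\beta}{u^N} = \frac{v^N - \alpha u}{v^{N+1}} \]
define regular functions on it. They satisfy $\varphi u + \psi v = 1$, so $U(\mathbf{h}) \cap D(s)$ is affine by Proposition \ref{affine:criteria}(a). Since $1 - s \in I$, the scheme $U(\mathbf{h}) \cap D(1-s)$ is closed in $D(1-s)$ and hence also affine. The sets $D(s)$ and $D(1-s)$ cover $\Spec R$, so $U(\mathbf{h}) \to \Spec R$ is an affine morphism, and $U(\mathbf{h})$ is affine.
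\end{proof}

\begin{lemma} \label{patching}
Suppose that $s_1, \dots, s_m$ generate the unit ideal of $R$ and that $\ara IR_{s_i} \leq c$ for all $i$. Then there are elements $\mathbf{h} = h_1, \dots, h_c$ of $I$ such that $U(\mathbf{h})$ is affine.
\end{lemma}

\begin{proof}
We argue by induction on $m$. If $m = 1$, then $\ara I \leq c$, and we can make $U(\mathbf{h})$ empty. Suppose that $m > 1$. After replacing the $s_i$ with suitable multiples, we may assume that $s_1 + \cdots + s_m = 1$. Set $t = 1 - s_m$.

The elements $s_1, \dots, s_{m-1}$ generate the unit ideal of $R_t$. By induction, there are elements $\mathbf{f} = f_1, \dots, f_c$ of $IR_t$ such that $\Spec R_t/(\mathbf{f}) \setminus V(I)$ is affine. Multiplying by a power of $t$, we may assume that the $f_j$ come from $tI \subseteq R$. Let $q$ be given by Lemma \ref{perturbation} for $R_t$ and $\mathbf{f}$. Choose $g_1, \dots, g_c \in I$ defining $V(I)$ on $D(s_m)$, and set
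\[ h_j = f_j + g_j^q. \]
Then $U(\mathbf{h}) \cap D(t)$ is affine by the choice of $q$. On the other hand, a prime containing $t$ and every $h_j$ contains every $g_j$ and does not contain $s_m$, so it contains $I$. Therefore, $U(\mathbf{h}) \subseteq D(t)$, and $U(\mathbf{h})$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local:global}]
For $\p \in V(I)$, there are $c$ elements of $I$ generating an ideal of $R_\p$ that contains a power of $I_\p$. As $I$ is finitely generated, the same containment holds in $R_s$ for some $s \notin \p$. For $\p \notin V(I)$, any $s \in I \setminus \p$ satisfies $\ara IR_s \leq 1 \leq c$. Finitely many of these elements $s$ generate the unit ideal, so the theorem follows from Lemma \ref{patching} and Corollary \ref{affine:residual}.
\end{proof}

This completes the proof of the Main Theorem. By Proposition \ref{sharpness}, the arithmetic rank of an ideal can exceed that of all its localizations by one. We do not know whether a difference of two occurs.

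\begin{question}
If $\ara I_\p \leq c$ for all $\p \in V(I)$, is $\ara I \leq c+1$?
\end{question}

\end{document}
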